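\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{lmodern}
\usepackage[english]{babel}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\renewcommand{\P}{{\rm P}}
\newcommand{\E}{{\rm E}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\ex}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title{Flips on large triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Markov chain on the triangulations of a convex $N$-gon which flips a uniformly chosen diagonal at each step. Aldous conjectured that its relaxation time is of order $N^{3/2}$. We disprove this conjecture: the relaxation time is at least $N^a$ for every $a<1.7387\ldots$ and $N$ large. We obtain the same bound for branch rotations on cladograms. The slow observable is the probability that a branch of the tree catches fire, when the marks which start the fire form an independent renewal set. The exponent comes from a non-intersection problem for three renewal sets.
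\end{abstract}

\section{Introduction}\label{section1}

Given a triangulation of a convex polygon with $N\ge4$ vertices, each of its $N-3$ diagonals lies in a quadrilateral formed by two triangles. To \emph{flip} this diagonal is to replace it by the other diagonal of the quadrilateral. The \emph{triangulation walk} is the Markov chain which, at each step, stays put with probability $1/2$ and otherwise flips a diagonal chosen uniformly at random. Equivalently, it performs a random rotation in the dual binary tree. The chain is irreducible and symmetric, so its invariant law is uniform. We study its relaxation time $\trel$, the inverse of its spectral gap, and its mixing time $\tmix$, the first time at which it is within total variation distance $1/4$ of equilibrium from every starting point.

The question of the speed of this walk was raised by Aldous \cite{Aldous94}, who conjectured that $\trel$ is of order $N^{3/2}$, see \cite{AldousOP}. Molloy, Reed \& Steiger \cite{MRS} proved a lower bound of this order, together with a polynomial upper bound. The upper bound on $\trel$ was then lowered to $O(N^4)$ by McShine \& Tetali \cite{MT}, to $N^3$ up to logarithmic factors by Eppstein \& Frishberg \cite{EF}, and to $N^2$ up to logarithmic factors by Alev, Frishberg, Sarantis \& Tetali \cite{AFST}. As far as we know, the lower bound has not been improved.

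Our first result shows that the conjectured exponent is wrong. Let $\theta$ be the solution in $(0,1/4)$ of
\begin{equation}\label{eq:theta}
\Gamma(\tfrac12+\theta)\,\Gamma(1-\theta)=\theta\,\Gamma(\tfrac14)^2 .
\end{equation}
The left-hand side is log-convex and symmetric about $1/4$, so it decreases on $[0,1/4]$, from $\sqrt\pi$ to $\Gamma(3/4)^2<\Gamma(1/4)^2/4$. Hence $\theta$ exists, is unique, and exceeds $\Gamma(3/4)^2/\Gamma(1/4)^2>0.114$. Numerically $\theta=0.1193\ldots$

\begin{thm}\label{thm:triangulations}
Fix $a<3/2+2\theta=1.7387\ldots$ For every $N$ large enough, the triangulation walk on the $N$-gon satisfies
\[
\trel\ge N^a\qquad\text{and}\qquad\tmix\ge N^a .
\]
\end{thm}

The conjecture in \cite{AldousOP} also concerns a chain used in phylogenetics. A \emph{cladogram} is an unrooted tree with $N$ labelled leaves in which all the other vertices have degree three. Each of its $N-3$ internal edges groups the four subtrees around it into two pairs. A \emph{branch rotation}, or nearest neighbour interchange, replaces this pairing by one of the two others. The \emph{branch rotation chain} stays put with probability $1/2$ and otherwise performs one of the $2(N-3)$ rotations, chosen uniformly at random. Its invariant law is again uniform.

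\begin{thm}\label{thm:cladograms}
The bounds of Theorem \ref{thm:triangulations} also hold for the branch rotation chain on cladograms with $N$ leaves.
\end{thm}

The proofs bear a resemblance to the study of fires on trees, a model due to Bertoin \cite{Bertoin}. There, a vertex escapes the fires exactly when its branch in a binary tree, the cut-tree, carries no mark. Marzouk \cite{Marzouk} analyses this event for recursive trees by viewing the sizes of the subtrees which hang from the branch as the steps of a random walk, using a coupling of Iksanov \& M\"ohle \cite{IM}. He also expresses moments as probabilities that no mark is met. Here we consider a branch of the tree on which our chain acts. The cumulated sizes of the subtrees along the branch form a renewal set of index $1/2$. We throw marks on the integers, and take as an observable the conditional probability, given the tree, that this set carries a mark.

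With independent marks, as in \cite{Bertoin,Marzouk}, this observable only yields the bound $N^{3/2}$. We use instead strongly correlated marks, which form a renewal set of index $3/4$. A flip then matters only if it adds or removes the \emph{only} marked point of the branch, and the square of its effect is the probability that this happens for two independent sets of marks. We are thus led to the following problem. Let $S$, $R$ and $R'$ be independent renewal sets started from $0$, with respective indices $1/2$, $3/4$ and $3/4$ (the step laws are given in Section \ref{section21}), and set
\[
A(t)\coloneqq\P\big(S\cap(R\cup R')\cap[1,t]=\varnothing\big),\qquad t\ge0 .
\]
The probability that $S$ avoids $R$ alone is of order $t^{-1/4}$, which gives $N^{3/2}$ once more. The gain comes from the second set of marks.

\begin{thm}\label{thm:two_fires}
For every $\alpha\in[0,\theta)$, there exists $C<\infty$ such that $A(t)\le C(1+t)^{-1/4-\alpha}$ for every $t\ge0$.
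\end{thm}

We do not determine the true exponent of the triangulation walk, which lies between $3/2+2\theta$ and $2$, and we do not claim that our observable is optimal. Note that Theorem \ref{thm:triangulations} cannot be obtained from a bottleneck: by \cite{EF}, the bottleneck ratio of the walk is $N^{-3/2}$ up to a logarithmic factor.

Let us also credit some classical ideas. Measuring a set by the probability that an independent random fractal hits it is a standard way to estimate capacities, see Lyons \cite{Lyons} and Peres \cite{Peres}. Theorem \ref{thm:two_fires} bounds an intersection exponent in the sense of Lawler \cite{Lawler}. The reduction of a three-body problem with contact interactions to a transcendental equation such as \eqref{eq:theta} goes back, in physics, to Skorniakov \& Ter-Martirosian \cite{STM} and Danilov \cite{Danilov}. None of these results is used in the proofs.

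The paper has three further sections. In Section \ref{section2}, we define the observable and estimate it for a general random set, assuming Theorem \ref{thm:two_fires}. We apply these estimates to the two chains in Section \ref{section3}. Section \ref{section4} contains the proof of Theorem \ref{thm:two_fires}. Throughout, $c$ and $C$ denote positive and finite constants which may change from line to line, $a\asymp b$ means $cb\le a\le Cb$, and $[m]=\{1,\dots,m\}$.

\section{Renewal sets and fires}\label{section2}

\subsection{A family of renewal sets}\label{section21}

For $\gamma\in(0,1)$, let $q_\gamma$ be the law on the positive integers with generating function $1-(1-z)^\gamma$, known as the Sibuya distribution. A \emph{renewal set of index $\gamma$} is the range of a random walk started from $0$ with step law $q_\gamma$. Set
\[
u_\gamma(t)\coloneqq\frac{\gamma(\gamma+1)\cdots(\gamma+t-1)}{t!}\ \underset{t\to\infty}{\sim}\ \frac{t^{\gamma-1}}{\Gamma(\gamma)},\qquad t\ge0,
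\]
with $u_\gamma(0)=1$ and $u_\gamma(t)=0$ for $t<0$. This sequence has generating function $(1-z)^{-\gamma}$. It follows that $u_\gamma(t)$ is the probability that $t$ belongs to the renewal set, and that $u_{1-\gamma}(j)$ is the probability that a step exceeds $j$. In particular $q_\gamma(i)=\gamma\,u_{1-\gamma}(i-1)/i$. We abbreviate
\[
q\coloneqq q_{1/2},\qquad u\coloneqq u_{1/2},\qquad v\coloneqq u_{3/4}.
\]
In terms of the Catalan numbers $\Cat_j\asymp4^j(1+j)^{-3/2}$, we have
\begin{equation}\label{eq:catalan}
q(g)=2\cdot4^{-g}\,\Cat_{g-1},\qquad g\ge1 .
\end{equation}

For $t\in\Z$, the \emph{overshoot} $O_t$ of a renewal set is the distance from $t$ to the first point of the set in $[t,\infty)$. Note that $O_t=-t$ for $t\le0$.

\begin{lem}\label{lem:overshoot}
For a renewal set of index $\gamma$, and for $t\ge1$ and $j\ge0$,
\[
\P(O_t=j)=\frac{t}{t+j}\,u_\gamma(t)\,u_{1-\gamma}(j).
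\]
\end{lem}

\begin{proof}
Let $k=t+j$ and $b(s)=s\,u_\gamma(s)\,u_{1-\gamma}(k-s)$. For $0\le s<k$ and $i=k-s$, we have
\[
b(s+1)-b(s)=u_\gamma(s)\,u_{1-\gamma}(i-1)\Big(s+\gamma-s\,\frac{i-\gamma}{i}\Big)=k\,u_\gamma(s)\,q_\gamma(k-s).
\]
Therefore $\P(O_t=j)=\sum_{s=0}^{t-1}u_\gamma(s)q_\gamma(k-s)=b(t)/k$.
\end{proof}

We shall also need a stationary version of the renewal set. Fix $m\ge1$ and let
\[
M_\gamma\coloneqq\sum_{j=0}^{m-1}u_{1-\gamma}(j)\asymp m^{1-\gamma}.
\]
Choose a first point $x_1\in[m]$ with probability $u_{1-\gamma}(x_1-1)/M_\gamma$, and run the random walk from $x_1$ until it leaves $[m]$. The set of points visited in $[m]$ has law
\[
Q_\gamma(\{x_1<\dots<x_k\})=\frac1{M_\gamma}\,u_{1-\gamma}(x_1-1)\prod_{i=1}^{k-1}q_\gamma(x_{i+1}-x_i)\;u_{1-\gamma}(m-x_k).
\]

\begin{lem}\label{lem:palm}
Under $Q_\gamma$, each $x\in[m]$ belongs to the set with probability $1/M_\gamma$. On this event, the parts of the set to the right and to the left of $x$, seen from $x$, are independent renewal sets of index $\gamma$, restricted respectively to $[0,m-x]$ and $[0,x-1]$.
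\end{lem}

\begin{proof}
If $x=x_i$, then $M_\gamma Q_\gamma(\{x_1,\dots,x_k\})$ is the product of a factor which depends on $x_i,\dots,x_k$ and a factor which depends on $x_1,\dots,x_i$. These factors are the laws of the two restricted renewal sets.
\end{proof}

\subsection{General results}\label{section22}

Let $\mathcal R$ have law $Q_{3/4}$. We think of its points as marks, and say that a set burns when it contains a mark. For a deterministic set $X\subset[m]$, define
\[
f_m(X)\coloneqq\P(\mathcal R\cap X\ne\varnothing)
\qquad\text{and}\qquad
\mathcal I_m(X)\coloneqq\sum_{x\in X}\big(f_m(X)-f_m(X\setminus\{x\})\big)^2 .
\]
Consider now random sets $X\subset[m]$, for a family of values of $m$. We introduce three hypotheses, in which the constants do not depend on $m$:
\begin{align}
\P(X=B)&\le C\,Q_{1/2}(B)&&\text{for every non-empty }B\subset[m],\tag{$H_1$}\label{H1}\\
\P(x\in X)&\ge c\,m^{-1/2}&&\text{for every }x\in[m],\tag{$H_2$}\label{H2}\\
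\P(X=\varnothing)&\ge c.\tag{$H_3$}\label{H3}
\end{align}

\begin{pro}\label{pro:general}
Assume \eqref{H1}, \eqref{H2} and \eqref{H3}, and fix $\alpha\in[0,\theta)$. Then, with constants which do not depend on $m$,
\[
\Var(f_m(X))\ge c\qquad\text{and}\qquad\E[\mathcal I_m(X)]\le C\,m^{-1/2-2\alpha}.
\]
\end{pro}

\begin{proof}
Take $\mathcal R$ independent of $X$ and let $V=|X\cap\mathcal R|$. By \eqref{H2} and Lemma \ref{lem:palm}, we have $\E[V]\ge c\,m^{1/4}$. By \eqref{H1} and the same lemma,
\[
\E[V^2]\le\frac{C}{M_{1/2}M_{3/4}}\sum_{1\le x\le y\le m}u(y-x)\,v(y-x)\le C\,m^{-3/4}\cdot m\cdot m^{1/4}=C\,m^{1/2}.
\]
Hence $\E[f_m(X)]=\P(V>0)\ge\E[V]^2/\E[V^2]\ge c$. Since $f_m(\varnothing)=0$, we deduce from \eqref{H3} that
\[
\Var(f_m(X))\ge\P(X=\varnothing)\,\E[f_m(X)]^2\ge c .
\]

For the second bound, \eqref{H1} allows us to assume that $X$ has law $Q_{1/2}$. For a deterministic set $B$ and $x\in B$, we have $f_m(B)-f_m(B\setminus\{x\})=\P(\mathcal R\cap B=\{x\})$. Thus, with $\mathcal R'$ a further independent copy of $\mathcal R$,
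\[
\E[\mathcal I_m(X)]=\sum_{x=1}^m\P\big(\mathcal R\cap X=\mathcal R'\cap X=\{x\}\big)
=\frac{1}{M_{1/2}M_{3/4}^2}\sum_{x=1}^mA(x-1)\,A(m-x),
\]
where we applied Lemma \ref{lem:palm} to each of the three sets. The prefactor is of order $m^{-1}$. By Theorem \ref{thm:two_fires}, the last sum is at most $Cm^{1-2(1/4+\alpha)}$.
\end{proof}

\subsection{The case of renewal bridges}\label{section23}

The \emph{bridge of length $n$} is the set $S\cap[0,n]$ conditioned on $n\in S$, where $S$ is a renewal set of index $1/2$. It takes the value $\{0=x_0<\dots<x_k=n\}$ with probability
\begin{equation}\label{eq:bridge}
\frac1{u(n)}\prod_{i=1}^kq(x_i-x_{i-1}).
\end{equation}
For $n\ge3$, set $m=\lfloor n/3\rfloor$. We call \emph{middle part} of a set $\Sigma\subset\{0,\dots,n\}$ the set $\{x\in[m]:m+x\in\Sigma\}$.

\begin{lem}\label{lem:bridge}
The middle part of the bridge of length $n$ satisfies \eqref{H1}, \eqref{H2} and \eqref{H3}.
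\end{lem}

\begin{proof}
Read the bridge from $0$ up to its first point in $\{m+1,\dots,2m\}$, and from $n$ down to its last one. We see that the middle part equals $B=\{x_1<\dots<x_k\}$ with probability
\[
\frac1{u(n)}\,\P(O_{m+1}=x_1-1)\prod_{i=1}^{k-1}q(x_{i+1}-x_i)\;\P(O_{n-2m}=m-x_k),
\]
where the overshoots are those of $S$. By Lemma \ref{lem:overshoot}, and since $u$ is decreasing, this is at most $u(m)^2u(n)^{-1}M_{1/2}\,Q_{1/2}(B)$, which gives \eqref{H1}.

Next, a point $y$ belongs to the bridge with probability $u(y)u(n-y)/u(n)\ge u(n)$, which gives \eqref{H2}. Finally, the middle part is empty with probability
\[
\frac1{u(n)}\sum_{a=0}^m\ \sum_{b=2m+1}^nu(a)\,q(b-a)\,u(n-b)\ge c\,n^2\,u(n)\,q(n)\ge c,
\]
which gives \eqref{H3}.
\end{proof}

\section{Relaxation of the two chains}\label{section3}

We recall two standard facts, see Levin \& Peres \cite[Chapters 12 and 13]{LP}. Let $(T_i)_{i\ge0}$ be a finite, irreducible, lazy and reversible Markov chain in equilibrium. Then, for every non-constant function $F$,
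\begin{equation}\label{eq:variational}
\trel\ge\frac{\Var(F(T_0))}{\Dir(F)},\qquad\text{where}\quad\Dir(F)\coloneqq\frac12\,\E\big[(F(T_1)-F(T_0))^2\big].
\end{equation}
Moreover $\tmix\ge(\trel-1)\ln2$. For both theorems, it is therefore enough to prove that $\trel\ge cN^{3/2+2\alpha}$ for every $\alpha\in[0,\theta)$ and $N$ large.

We begin with triangulations. Label the vertices of the polygon $0,\dots,N-1$ in cyclic order, and set $n=\lfloor N/2\rfloor-1$ and $n'=N-2-n$. The vertices $0,\dots,n$ are called \emph{left} and the other ones \emph{right}. An edge of a triangulation $T$, either a side or a diagonal, is \emph{crossing} if it joins a left vertex to a right vertex. The crossing edges are those met by the branch of the dual tree which goes from the side $\{N-1,0\}$ to the side $\{n,n+1\}$. Let $\Sigma(T)$ be the set of left endpoints of the crossing edges, and let $X(T)$ be its middle part.

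\begin{lem}\label{lem:law}
If $T$ is a uniform random triangulation, then $X(T)$ satisfies \eqref{H1}, \eqref{H2} and \eqref{H3}.
\end{lem}

\begin{proof}
We decompose $T$ along the branch. Two consecutive crossing edges bound a triangle, whose third side joins either two left vertices or two right vertices. If the labels of these two vertices differ by $g$, then the polygon cut off by this side can be triangulated in $\Cat_{g-1}$ ways. If there are $k$ triangles of the first kind and $l$ of the second kind, they can be interlaced in $\binom{k+l}{l}$ ways.

Let $\sigma_l$ be the sum of $l$ independent steps with law $q$. Using \eqref{eq:catalan} and $n+n'=N-2$, we obtain
\begin{equation}\label{eq:law}
\P\big(\Sigma(T)=\{0=x_0<\dots<x_k=n\}\big)
=\frac{4^{N-2}}{\Cat_{N-2}}\prod_{i=1}^kq(x_i-x_{i-1})\sum_{l=1}^{n'}\binom{k+l}{l}2^{-k-l}\,\P(\sigma_l=n').
\end{equation}
Comparing generating functions shows that $2\sigma_l-l$ is distributed as the hitting time of $l$ by a simple random walk $W$ started from $0$. The hitting time theorem then gives, for $l\le n'$,
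\[
\P(\sigma_l=n')=\frac{l}{2n'-l}\,\P(W_{2n'-l}=l)\le\frac1{n'} .
\]
Here we used that $\P(W_s=l)\le1/(l+1)$, because each of the values $-l,-l+2,\dots,l$ is at least as likely as $l$. Since $\sum_{l\ge0}\binom{k+l}{l}2^{-k-l}=2$, the probability \eqref{eq:law} is at most $CN^{1/2}\prod_iq(x_i-x_{i-1})$, hence at most a constant times \eqref{eq:bridge}. Thus \eqref{H1} follows from Lemma \ref{lem:bridge}.

A given triangle belongs to $T$ with probability $\Cat_i\Cat_j\Cat_l/\Cat_{N-2}$, for some $i,j,l\ge0$ with sum $N-3$. This is always at least $cN^{-3}$. If one side of the triangle is a side of the polygon, then one of the three indices vanishes and the probability is at least $cN^{-3/2}$.

Fix a left vertex $x\ge1$. As $y$ ranges over the right vertices, the events that $T$ contains the triangle $\{x-1,x,y\}$ are disjoint, and each implies $x\in\Sigma(T)$. This proves \eqref{H2}.

Finally, consider the triangles $\{a,b,y\}$ with $0\le a\le m$, $2m<b\le n$ and $y$ a right vertex. There are at least $cN^3$ of them. If $T$ contains one, then $a$ and $b$ are consecutive elements of $\Sigma(T)$, so $X(T)$ is empty and $T$ contains no other triangle of this family. This proves \eqref{H3}.
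\end{proof}

\begin{lem}\label{lem:flip}
A flip either leaves $\Sigma(T)$ unchanged, or adds one point to it, or removes one point from it. For each $x\in\Sigma(T)$, at most one flip of $T$ removes $x$.
\end{lem}

\begin{proof}
Consider the quadrilateral in which the flip occurs. Only its left vertices can change status. If it has no left vertex, or four, then neither of its diagonals is crossing and nothing changes. If it has one or two left vertices, then each of them lies on a crossing side of the quadrilateral, so it belongs to $\Sigma$ before and after the flip.

Suppose that it has three left vertices $a<x<b$ and one right vertex $y$. Then $a$ and $b$ belong to $\Sigma$ before and after the flip. The vertex $x$ belongs to $\Sigma$ when the diagonal $\{x,y\}$ is present, and does not when $\{a,b\}$ is present. In particular, a flip which removes $x$ must be that of the unique crossing edge at $x$.
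\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:triangulations}]
Let $F(T)=f_m(X(T))$, and let $T$ be uniform. The reverse of a flip which adds a point to $\Sigma$ is a flip which removes it, so these two kinds of flips contribute equally to $\Dir(F)$. Lemma \ref{lem:flip} then gives
\[
\Dir(F)=\frac{1}{4(N-3)}\,\E\bigg[\sum_{T'}\big(F(T')-F(T)\big)^2\bigg]\le\frac{\E[\mathcal I_m(X(T))]}{2(N-3)},
\]
where $T'$ ranges over the $N-3$ flips of $T$. By Lemma \ref{lem:law} and Proposition \ref{pro:general}, we have $\Dir(F)\le CN^{-3/2-2\alpha}$ and $\Var(F(T))\ge c$. We conclude by \eqref{eq:variational}.
\end{proof}

For cladograms, the branch is exactly a bridge.

\begin{proof}[Proof of Theorem \ref{thm:cladograms}]
Set $n=N-2$. In a cladogram $T$, let $g_1,\dots,g_k$ be the numbers of leaves of the subtrees which hang from the path from leaf $1$ to leaf $2$, in order. Let $\Sigma(T)=\{0,g_1,g_1+g_2,\dots,n\}$, and let $X(T)$ be its middle part. The number of rooted binary trees with $g$ labelled leaves is $(2g-3)!!=g!\,2^gq(g)$. Hence $n!\,2^n\prod_iq(g_i)$ cladograms correspond to a given sequence $g_1,\dots,g_k$. If $T$ is uniform, then $\Sigma(T)$ is thus a bridge of length $n$, and Lemma \ref{lem:bridge} applies.

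The internal edges of the path correspond to the points $x\in\Sigma(T)\setminus\{0,n\}$. One of the two rotations at such an edge merges the two adjacent hanging subtrees, and so removes $x$. The other one swaps them, and so replaces $x$ by a point $x'$, possibly equal to $x$. The rotations at an edge which joins the path to a hanging subtree are the reverses of the merging ones. All the remaining rotations leave $\Sigma(T)$ unchanged.

Let $F(T)=f_m(X(T))$ and $I=\E[\mathcal I_m(X(T))]$, and consider the expected sum of $(F(T')-F(T))^2$ over all rotations $T'$ of $T$. The merging rotations contribute $I$, and so do their reverses. For a swap, we have $\Sigma(T)\setminus\{x\}=\Sigma(T')\setminus\{x'\}$, and the map $(T,x)\mapsto(T',x')$ is an involution. Passing through this common subset and using $(r+s)^2\le2r^2+2s^2$, we see that the swaps contribute at most $4I$. Therefore
\[
\Dir(F)\le\frac{6I}{8(N-3)},
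\]
and we conclude by Proposition \ref{pro:general} and \eqref{eq:variational}.
\end{proof}

\section{On the probability of escaping two fires}\label{section4}

It remains to prove Theorem \ref{thm:two_fires}. From now on, $O_t$ and $O_t'$ denote the overshoots of $R$ and $R'$. We call \emph{collision} a point of $S\cap(R\cup R')$. The plan is to count the collisions, weighting each of them by a function $\psi$ of the overshoot of the other set of marks, and to decompose this count at the first positive collision. We first need two lemmas on the expected count.

We say that $\psi:\{0,1,\dots\}\to(0,\infty)$ has \emph{slopes in $[a,b]$} if $\psi(0)=1$ and
\[
\Big(\frac{1+j}{1+i}\Big)^a\le\frac{\psi(j)}{\psi(i)}\le\Big(\frac{1+j}{1+i}\Big)^b\qquad\text{for all }0\le i\le j .
\]
We call $\psi$ \emph{admissible} if it has slopes in $[-1/8,1/2]$. For such a function, and for $t,y\ge0$ and $s\in\Z$, define
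\begin{align*}
h(s)&\coloneqq\E[\psi(O_s)],\\
D(t,y)&\coloneqq u(t)\big(2v(t)h(t)-v(t)h(t-y)-v(t-y)h(t)\big),\\
\Delta(y)&\coloneqq\sum_{t\ge0}D(t,y).
\end{align*}
Note that $h(s)=\psi(-s)$ for $s\le0$, and that $D(t,0)=0$. For $\alpha\in[0,1/4)$, set also
\[
\zeta\coloneqq\frac14+\alpha,\qquad\kappa\coloneqq\frac{\sin(\pi/4)}{\sin(\pi\zeta)},
\]
and
\[
J(\alpha)\coloneqq\int_0^\infty\Big(2\kappa\,x^{\alpha-3/4}-x^{-3/4}|x-1|^\alpha\big(\ind_{x<1}+\kappa\ind_{x>1}\big)-\kappa\,x^{\alpha-1/2}(x-1)^{-1/4}\ind_{x>1}\Big)\,\d x .
\]

\begin{lem}\label{lem:estimates}
In the first two assertions, the constants are uniform over admissible functions $\psi$.
\begin{enumerate}[label=(\roman*)]
\item\label{est1} We have $h(s)\asymp\psi(|s|)$ for $s\in\Z$.
\item\label{est2} We have $\sum_{t\ge0}|D(t,y)|\le C\,y^{1/4}\psi(y)$ for $y\ge0$.
\item\label{est3} Fix $\alpha\in[0,1/4)$. Let $y_k\to\infty$ and $\eta_k\to0$, and let $\psi_k$ have slopes in $[\alpha-\eta_k,\alpha+\eta_k]$. Then the corresponding functions $\Delta_k$ satisfy
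\[
\lim_{k\to\infty}\frac{\Delta_k(y_k)}{y_k^{1/4}\,\psi_k(y_k)}=\frac{J(\alpha)}{\Gamma(1/2)\,\Gamma(3/4)} .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For \ref{est1}, we may assume that $s\ge1$. By Lemma \ref{lem:overshoot},
\begin{equation}\label{eq:h}
\frac{h(s)}{\psi(s)}=\sum_{j\ge0}\frac{\psi(j)}{\psi(s)}\,\frac{s\,v(s)\,u_{1/4}(j)}{s+j}.
\end{equation}
With $x=(1+j)/s$, the $j$-th term is at most $Cs^{-1}\max(x^{-7/8},x^{-1/4})/(1+x)$. This is $s^{-1}$ times a decreasing and integrable function of $x$, so the sum is bounded above. The terms with $s\le j\le2s$ bound it below.

For \ref{est2}, let $y\ge1$, and write $x=(1+t)/y$ and $\bar x=(1+|t-y|)/y$. If $t\le2y$, we bound the three terms of $D$ separately with \ref{est1}. Since $x$ and $\bar x$ are at most $3$ and one of them is at least $1/2$, we get
\begin{equation}\label{eq:dom1}
\frac{y^{3/4}}{\psi(y)}\,|D(t,y)|\le C\big(x^{-7/8}+x^{-3/4}\bar x^{-1/8}+\bar x^{-1/4}\big)\le C\big(x^{-7/8}+\bar x^{-1/4}\big).
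\end{equation}
If $t>2y$, then
\[
\frac{v(t-y)}{v(t)}=\prod_{s=t-y+1}^t\frac{s}{s-1/4}=1+O(y/t).
\]
By Lemma \ref{lem:overshoot}, the ratio $\P(O_{t-y}=j)/\P(O_t=j)$ is then $1+O(y/t)$, uniformly in $j$. Hence $h(t-y)/h(t)=1+O(y/t)$, and
\begin{equation}\label{eq:dom2}
\frac{y^{3/4}}{\psi(y)}\,|D(t,y)|\le C\,\frac{y^{3/4}}{\psi(y)}\,u(t)v(t)h(t)\,\frac yt\le C\,x^{-5/4}.
\end{equation}
Summing \eqref{eq:dom1} and \eqref{eq:dom2} over $t$ proves \ref{est2}.

In the setting of \ref{est3}, the functions $\psi_k$ are admissible for $k$ large. For any sequence $s_k\to\infty$ and any $x>0$, we have $\psi_k(\lfloor xs_k\rfloor)/\psi_k(s_k)\to x^\alpha$. Dominated convergence in \eqref{eq:h} gives
\[
\lim_{k\to\infty}\frac{h_k(s_k)}{\psi_k(s_k)}=\frac{1}{\Gamma(3/4)\Gamma(1/4)}\int_0^\infty\frac{x^{\alpha-3/4}}{1+x}\,\d x=\kappa .
\]
Consequently, for every $x\in(0,\infty)\setminus\{1\}$, the quantity
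\[
\Gamma(1/2)\,\Gamma(3/4)\,\frac{y_k^{3/4}}{\psi_k(y_k)}\,D_k(\lfloor xy_k\rfloor,y_k)
\]
converges to the integrand of $J(\alpha)$. By \eqref{eq:dom1} and \eqref{eq:dom2}, it is bounded by a fixed integrable function of $x$, and \ref{est3} follows.
\end{proof}

The next computation is the origin of \eqref{eq:theta}.

\begin{lem}\label{lem:J}
For $\alpha\in[0,1/4)$, we have
\[
J(\alpha)=\frac{\pi\cos(\pi\alpha)}{\Gamma(\frac14)\,\Gamma(1-\alpha)\,\Gamma(1+\zeta)\sin^2(\pi\zeta)}\Big(\Gamma(\tfrac12+\alpha)\,\Gamma(1-\alpha)-\alpha\,\Gamma(\tfrac14)^2\Big).
\]
In particular, $J(\alpha)>0$ for $\alpha\in[0,\theta)$.
\end{lem}

\begin{proof}
For $b>-1$ and $0<\zeta<1$, the change of variable $w=1/x$ on $(1,\infty)$ gives
\begin{align*}
\int_0^\infty\big(x^{\zeta-1}-x^{\zeta-1-b}(x-1)^b\,\ind_{x>1}\big)\,\d x
&=\frac1\zeta+\int_0^1w^{-\zeta-1}\big(1-(1-w)^b\big)\,\d w\\
&=-\frac{\Gamma(-\zeta)\,\Gamma(1+b)}{\Gamma(1+b-\zeta)}.
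\end{align*}
The last equality is the beta integral when $\operatorname{Re}\zeta<0$, and it extends analytically to $\operatorname{Re}\zeta<1$, $\zeta\ne0$. Applying this formula with $b=\alpha$ and with $b=-1/4$, we find
\[
J(\alpha)=-\frac{\Gamma(\frac14)\,\Gamma(1+\alpha)}{\Gamma(1+\zeta)}-\kappa\,\Gamma(-\zeta)\bigg(\frac{\Gamma(1+\alpha)}{\Gamma(\frac34)}+\frac{\Gamma(\frac34)}{\Gamma(\frac12-\alpha)}\bigg).
\]
We now apply the reflection formula to $\Gamma(-\zeta)$, $\Gamma(\frac34)$ and $\Gamma(\frac12-\alpha)$:
\[
\Gamma(1+\zeta)\sin^2(\pi\zeta)\,J(\alpha)=\Gamma(\tfrac14)\,\Gamma(1+\alpha)\big(\tfrac12-\sin^2(\pi\zeta)\big)+\frac{\pi\cos(\pi\alpha)\,\Gamma(\frac12+\alpha)}{\Gamma(\frac14)} .
\]
The claim follows, since $\sin^2(\pi\zeta)-\frac12=\sin(\pi\alpha)\cos(\pi\alpha)$ and $\Gamma(1+\alpha)\sin(\pi\alpha)=\pi\alpha/\Gamma(1-\alpha)$.
\end{proof}

Define the first positive collision and the corresponding overshoot by
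\[
\tau\coloneqq\min\{t\ge1:t\in S\cap(R\cup R')\}\qquad\text{and}\qquad Y\coloneqq\max(O_\tau,O_\tau').
\]
Thus $A(t)=\P(\tau>t)$, and at least one of $O_\tau$ and $O'_\tau$ vanishes. The proof has four steps. We first show that $Y$ has some finite moments. We then derive an identity which relates $\tau$ and $Y$. We use it a first time to improve the moments of $Y$, and a second time to transfer them to $\tau$.

\begin{proof}[Proof of Theorem \ref{thm:two_fires}]
\textsc{Step 1:} We show that $\tau$ is finite and that $\E[Y^s]<\infty$ for every $s\in(0,1/4)$. The set $S\cap R$ is the range of a renewal process, and it contains $t$ with probability $u(t)v(t)\asymp(1+t)^{-3/4}$. Let $\tau_1$ be its first positive point. Decomposing according to its last point in $[0,t]$, we get
\[
1=\sum_{r=0}^tu(r)v(r)\,\P(\tau_1>t-r)\ge c\,t^{1/4}\,\P(\tau_1>t).
\]
Hence $\tau\le\tau_1<\infty$ almost surely, and $\E[\tau_1^s]<\infty$. On the event $\{\tau\in R\}$, we have $\tau=\tau_1$ and $Y=O'_{\tau_1}$. Moreover $\tau_1$ is independent of $R'$. By symmetry, and by Lemma \ref{lem:estimates}\ref{est1} applied to $\psi(j)=(1+j)^s$,
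\[
\E[Y^s]\le2\,\E[(O'_{\tau_1})^s]\le C\,\E[(1+\tau_1)^s]<\infty .
\]

\textsc{Step 2:} Let $\psi$ be admissible and $z\in(0,1)$, and consider the weighted number of collisions
\[
\Lambda\coloneqq\sum_{t\ge0}z^t\,\ind_{t\in S}\big(\ind_{t\in R}\,\psi(O'_t)+\ind_{t\in R'}\,\psi(O_t)\big).
\]
If one of the sets $R$ and $R'$ is started from $y\ge0$ instead of $0$, then by independence the mean of $\Lambda$ becomes
\[
G_z(y)\coloneqq\sum_{t\ge0}z^t\,u(t)\big(v(t)h(t-y)+v(t-y)h(t)\big),
\]
which is finite by Lemma \ref{lem:estimates}\ref{est1}.

Now start the three sets from $0$. The term $t=0$ of $\Lambda$ equals $2$, and the terms with $0<t<\tau$ vanish. The overshoots of $S$, $R$ and $R'$ form a Markov chain indexed by $t$, for which $\tau$ is a stopping time. At this time, $S$ and one of the sets of marks have overshoot $0$, and the other one has overshoot $Y$. The strong Markov property gives
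\[
G_z(0)=2+\E[z^\tau G_z(Y)].
\]
Since $G_z(0)-G_z(y)=\sum_tz^tD(t,y)$, we may rewrite this as
\begin{equation}\label{eq:identity}
G_z(0)\,\E[1-z^\tau]=2-\E\bigg[z^\tau\sum_{t\ge0}z^tD(t,Y)\bigg].
\end{equation}

Suppose that
\begin{equation}\label{eq:moment}
\E[Y^{1/4}\psi(Y)]<\infty .
\end{equation}
By Lemma \ref{lem:estimates}\ref{est2} and dominated convergence, the right-hand side of \eqref{eq:identity} is bounded uniformly in $z$, and tends to $2-\E[\Delta(Y)]$ as $z\uparrow1$. The left-hand side is non-negative. Therefore \eqref{eq:moment} implies both
\begin{equation}\label{eq:consequences}
\E[\Delta(Y)]\le2\qquad\text{and}\qquad\sup_{0<z<1}G_z(0)\,\E[1-z^\tau]<\infty .
\end{equation}

\textsc{Step 3:} Let $s_0\coloneqq\sup\{s>0:\E[Y^s]<\infty\}$. We claim that $s_0\ge1/4+\theta$. Suppose not. By Step 1, the number $\alpha_0\coloneqq s_0-1/4$ then lies in $[0,\theta)$, so $J(\alpha_0)>0$ by Lemma \ref{lem:J}. By Lemma \ref{lem:estimates}\ref{est3}, there exist $\eta\in(0,1/8)$, $c_0>0$ and $y_0<\infty$ such that
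\[
\Delta(y)\ge c_0\,y^{1/4}\psi(y)
\]
for every $y\ge y_0$ and every $\psi$ with slopes in $[\alpha_0-\eta,\alpha_0+\eta]$. Indeed, otherwise we could build sequences $y_k$, $\eta_k$ and $\psi_k$ which contradict this lemma. For $y<y_0$, Lemma \ref{lem:estimates}\ref{est2} bounds $|\Delta(y)|$ by a constant $C_0$ which does not depend on $\psi$.

For $L\ge1$, the function
\[
\psi_L(y)\coloneqq(1+y)^{\alpha_0-\eta}\,\min(1+y,L)^{2\eta}
\]
has slopes in $[\alpha_0-\eta,\alpha_0+\eta]$. It satisfies \eqref{eq:moment}, because $Y$ has a finite moment of order $s_0-\eta$. The first bound in \eqref{eq:consequences} thus yields
\[
c_0\,\E\big[Y^{1/4}\psi_L(Y)\,\ind_{Y\ge y_0}\big]\le2+C_0 .
\]
The right-hand side does not depend on $L$. Letting $L\to\infty$, we obtain by monotone convergence that $\E[Y^{s_0+\eta}]<\infty$. This contradicts the definition of $s_0$.

\textsc{Step 4:} Fix $\alpha\in[0,\theta)$ and take $\psi(y)=(1+y)^\alpha$, which satisfies \eqref{eq:moment} by Step 3. For $t\ge1$ and $z=\ex^{-1/t}$, Lemma \ref{lem:estimates}\ref{est1} gives
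\[
G_z(0)\ge c\sum_{r=0}^t(1+r)^{\alpha-3/4}\ge c\,t^{1/4+\alpha}.
\]
On the other hand, $\E[1-z^\tau]\ge(1-\ex^{-1})\,\P(\tau>t)$. The second bound in \eqref{eq:consequences} now shows that $t^{1/4+\alpha}A(t)$ is bounded, which is the claim.
\end{proof}

\begin{rem}
The estimate of Step 1 alone gives Theorem \ref{thm:two_fires} with $\alpha=0$, and hence the bound $\trel\ge cN^{3/2}$ of \cite{MRS}. The conjecture of Aldous fails as soon as the second set of marks increases the non-intersection exponent, which in the argument above only requires that $J(0)>0$.
\end{rem}

\end{document}
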